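# Sphere Packings with Nearly Equal Radii

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kepler bound $\pi/\sqrt{18}$ holds for packings of unequal balls whose radii vary slowly, with a remainder term that measures defects. For congruent balls we find the optimal rate of stability: a density deficit $\delta$ allows a mean distance of order $\min(1,R^2\delta)$ from the close packings in windows of radius $R$, and no more.

## 1. Introduction and Review

Hales attaches a *decomposition star*, and a real number called its *score*, to each ball of a saturated packing of unit balls. The main theorem of [III] bounds the score by $8\,pt$ when the standard regions of the star are triangles and quadrilaterals, the pentagonal prism excepted. It also identifies the cases of equality. Hales and Ferguson removed the restrictions ([H], [VI], with corrections in [R]), and the resulting density bound has been formally verified [Fl]. We extend that bound to balls that are not congruent, and we determine its stability.

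A *packing* is a family of nonoverlapping balls $B(v,r_v)$ in $\mathbb R^3$. The centers $v\in\Lambda$ are its *vertices*. We call the packing *$\varepsilon$-graded* if
$$|r_v-r_w|\le\varepsilon|v-w|\qquad(v,w\in\Lambda).$$
This puts no bound on the ratio of the largest radius to the smallest.

A *periodic* packing is a finite packing of a flat torus $T$, and sums over its vertices are taken on $T$. Its *deficit* $\delta$ is defined by
$$\delta\operatorname{vol}T=\operatorname{vol}T-\sqrt{32}\sum_v r_v^3,$$
so that its density is $(1-\delta)\pi/\sqrt{18}$.

A *Barlow packing* is a stack of triangular layers of congruent balls, each layer resting in the hollows of the one below. The face-centered cubic (fcc) and hexagonal-close (hcp) packings are examples.

Two discrete sets are *$\eta$-close* in a ball if every point of either set in that ball is within $\eta$ of the other set. Fix a small absolute constant $\theta>0$; Sections 2 and 4 say how small. A vertex $v$ is *regular* if $\Lambda$ is $\theta r_v$-close in $B(v,100r_v)$ to a Barlow packing of balls of radius $r_v$. A regular vertex has twelve neighbors $w$ within distance $2.4r_v$, and we set
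$$e(v)=\sum_w\left(\frac{|v-w|-r_v-r_w}{r_v}+\Big(\frac{r_w}{r_v}-1\Big)^2\right).$$
For an irregular vertex set $e(v)=1$. When $\theta$ and $\varepsilon$ are small, $0\le e\le1$.

**Theorem 1.** *There are absolute constants $\varepsilon_0,c>0$ such that every periodic $\varepsilon_0$-graded packing satisfies*
$$\operatorname{vol}T-\sqrt{32}\sum_v r_v^3\ \ge\ c\sum_v r_v^3\,e(v).\tag{1.1}$$
*In particular its density is at most $\pi/\sqrt{18}$. Equality in this density bound holds only for Barlow packings of congruent balls.*

**Corollary.** *An $\varepsilon_0$-graded packing contained in a rectangular box fills at most the fraction $\pi/\sqrt{18}$ of the box. Every $\varepsilon_0$-graded packing of space with bounded radii has upper density at most $\pi/\sqrt{18}$. This includes every packing with radii in $[1,1+2\varepsilon_0]$.*

For congruent balls, (1.1) bounds the proportion of irregular vertices, and the mean gap between neighbors, by a constant times $\delta$. Deleting balls from the fcc packing, or dilating its set of centers, shows that this order is best possible.

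To compare a periodic packing of unit balls with a single Barlow packing over a large window, set
$$m_R(x)=\inf_{\mathcal B}\frac1{R^3}\Big(\sum_{v\in\Lambda\cap B(x,R)}\min(1,\operatorname{dist}(v,\mathcal B))+\sum_{b\in\mathcal B\cap B(x,R)}\min(1,\operatorname{dist}(b,\Lambda))\Big).$$
Here $\mathcal B$ runs over the vertex sets of all Barlow packings of unit balls. Let $M_R$ be the mean of $m_R$ over $T$.

**Theorem 2.** *There are absolute constants $c,C,R_0>0$ with the following properties.*

(a) *Every periodic packing of unit balls with deficit $\delta$ satisfies $M_R\le C\min(1,R^2\delta)$ for all $R\ge1$.*

(b) *For all $R\ge R_0$ and $0<\delta\le1$, some periodic packing of unit balls with deficit at most $\delta$ satisfies $M_R\ge c\min(1,R^2\delta)$.*

Thus a nearly optimal packing looks like a Barlow packing on scales small compared with $\delta^{-1/2}$, and this threshold is exact.

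In the plane, Blind [B] and G. Fejes Tóth [FT] showed that discs with radii in $[0.743,1]$ cannot beat the hexagonal packing. In space, numerical searches find no improvement on $\pi/\sqrt{18}$ for two radii with ratio above about $0.66$ [HST]. Rigorous upper bounds for several radii appear in [LOV] and [FP], but we know of no earlier proof of the bound $\pi/\sqrt{18}$ for any interval of radii.

In dimensions 8 and 24, Böröczky, Radchenko and Ramos [BRR] prove stability in windows of radius $|\log\delta|/\log|\log\delta|$. They also give a polycrystal that limits the radius to order $1/\delta$.

The proof of Theorem 1 treats two kinds of regions differently. Near an irregular vertex, Hales's theorem gives a definite loss of volume. The score has been used in this way for lattice gases by Mazel, Stuhl and Suhov [MSS]; see also [He]. Away from irregular vertices, we prove a new inequality for single tetrahedra and octahedra. It uses correction terms that cancel around a vertex, a device familiar from [III], and the variation of solid angles with radii, studied for tetrahedra by Cooper and Rivin [CR]. A slowly varying cutoff joins the two estimates.

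We do not find the optimal range of radii. The constant $\varepsilon_0$ is not even explicit, because Lemma 3.1 is proved by compactness. We rely on Hales's computer-assisted theorem, including its case of equality, but make no new computer calculations.

Sections 2–5 prove Theorem 1, and Sections 6–8 prove Theorem 2. Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line, and $\Omega(v)$ is the ordinary Voronoi cell of $v$.

## 2. Geometric Considerations

**2.1.** We recall the geometry of a Barlow packing of unit balls. Its layers are $h=\sqrt{8/3}$ apart. It determines a tiling of space by regular tetrahedra and octahedra of edge $2$, called *cells*. Eight tetrahedra and six octahedra meet at each vertex.

Every point of a cell is within $\sqrt2$ of one of its vertices, and at least $h$ from every vertex not on the cell. Two vertices less than $3$ apart span an edge or a diagonal of an octahedron.

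A *twin face* is a face between two congruent cells. The fcc tiling has none, and each regular tetrahedron or octahedron of edge $2$ belongs to exactly one fcc tiling. As we move from cell to cell, this fcc tiling is unchanged across an ordinary face and is reflected across a twin face. Its faces have four directions, any two of which meet at the angle $\arccos(1/3)$.

The twin faces of a Barlow tiling fill out some of its layers, the *twin planes*. Once a cell and the direction of the layers are fixed, any set of layers can be prescribed as the twin planes.

Finally, a packing of unit balls in which every ball touches twelve others in the fcc or hcp arrangement is a Barlow packing [DSP, §1.3].

**Lemma 2.2.** *Let $\theta$ be small and $t\ge50$. Suppose that $\Lambda$ is $2\theta$-close in $B(v,t)$ to a Barlow packing of unit balls, and that its vertices there are at least $1.9$ apart.*

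(1) *The convex hulls of the vertex sets corresponding to Barlow cells tile $B(v,t-10)$ face to face. They depend only on $\Lambda$, and we call them cells of $\Lambda$.*

(2) *For a vertex $w\in B(v,t-20)$, the cell $\Omega(w)$ lies in the union of the fourteen cells at $w$. For such a cell $S$, the set $S\cap\Omega(w)$ is the part of $S$ nearer to $w$ than to the other vertices of $S$.*

(3) *Up to congruence, a cell is an analytic function of its edge lengths. The volume of $S\cap\Omega(w)$ is a Lipschitz function of these lengths. So is the volume of $Q\cap\Omega(w)$, for a tetrahedron $Q$ formed by a diagonal and an equatorial edge of an octahedral cell.*

*Proof.* Cells are convex polyhedra with triangular faces, so the tiling survives a small motion of the vertices. Barlow cells are the tetrahedral and octahedral subgraphs of the contact graph. That graph is recovered from $\Lambda$ by joining vertices less than $2.4$ apart. This gives (1).

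Statement (2) follows from the strict inequality $\sqrt2<h$.

For an octahedron, the first part of (3) follows from infinitesimal rigidity [D] and the count $12=18-6$. The remaining sets are bounded convex sets cut out by planes that move smoothly with the vertices. ∎

## 3. Functions Related to the Score

In this section $\Lambda$ is a saturated packing of unit balls. We write $\operatorname{sol}$ for solid angle, and $\delta_{oct}$ for the density of unit balls in a regular octahedron of edge $2$. We use three facts from the work of Hales and Ferguson. The first two are constructions from [F]. The third is the theorem stated in [H, §1] and [VI, §1].

**(H1)** Up to measure zero, space is partitioned into the simplices of the *$Q$-system* and sets $V(v)\subset B(v,4)$, the parts of the $V$-cells outside the $Q$-system.

The $Q$-system contains every tetrahedron with edges at most $2.51$. Its other members are *quarters*: one edge, the diagonal, has length between $2.51$ and $\sqrt8$, and the others have length at most $2.51$. With any quarter, the system contains all quarters along the same diagonal.

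A point outside the $Q$-system lies in $V(v)$ for its nearest vertex $v$, unless the segment to $v$ crosses a *barrier*. A barrier is a face of a simplex in the $Q$-system, or a triangle of vertices with sides at most $2.51$.

**(H2)** If $\sigma(v)$ is the score of the star at $v$, then
$$\nu(v):=\frac{16\pi/3-\sigma(v)}{4\delta_{oct}}=\operatorname{vol}V(v)+\sum_{Q\ni v}\nu(Q,v),\qquad \nu(Q,v):=\frac{\frac43\operatorname{sol}(Q,v)-\sigma(Q,v)}{4\delta_{oct}}.$$
The scores $\sigma(Q,v)$ of the simplices are bounded, and $\sum_{v\in Q}\nu(Q,v)=\operatorname{vol}Q$.

For a nearly regular tetrahedron, or one of the four quarters of an octahedron, $\sigma(Q,v)$ is an average of the values $\operatorname{vor}(Q,w)$ over some vertices $w$ of $Q$. The function $\operatorname{vor}$ is analytic in the edge lengths. When $Q$ contains its circumcenter,
$$\operatorname{vor}(Q,w)=4\big(-\delta_{oct}\operatorname{vol}Q_w+\operatorname{sol}(Q,w)/3\big),$$
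where $Q_w$ is the part of $Q$ nearer to $w$ than to its other vertices.

**(H3)** The stars form a compact space, in which convergence includes convergence of the positions of the vertices near the center. The score is continuous on this space and has maximum $8\,pt$. Equivalently, $\nu\ge\sqrt{32}$. At a maximum, the other vertices within $2.51$ of the center are twelve in number and form the fcc or hcp kissing arrangement.

**Lemma 3.1.** *There are $R_1\ge300$ and $0<\kappa<1$ with the following property. If $\nu(u)<\sqrt{32}+\kappa$ for all vertices $u$ within $R_1$ of a vertex $v$, then $\Lambda$ is $\theta/2$-close in $B(v,200)$ to a Barlow packing.*

*Proof.* Otherwise take counterexamples $\Lambda_n$ with $v=0$, $R_1=n$, and $\kappa=1/n$. A subsequence converges locally to a packing $\Lambda_\infty$.

Each vertex of $\Lambda_\infty$ is a limit of vertices whose scores tend to $8\,pt$. By (H3) it is surrounded by the fcc or hcp arrangement. Hence $\Lambda_\infty$ is a Barlow packing, which contradicts the choice of $\Lambda_n$ for large $n$. ∎

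**Lemma 3.2.** *Let $\Lambda$ be periodic. There are numbers $0\le s(v)\le C$ such that, for every function $\psi$ on $T$,*
$$\Big|\sum_v\psi(v)\big(\nu(v)-\operatorname{vol}\Omega(v)\big)\Big|\le C\sum_v s(v)\operatorname*{osc}_{B(v,10)}\psi .$$
*If $\Lambda$ is $2\theta$-close in $B(v,50)$ to a Barlow packing, then $s(v)\le C\sum|\ell-2|$. This sum runs over the edge lengths $\ell$ of the cells at $v$.*

*Proof.* Let $X$ be a piece of the partition (H1), taken periodically. Put $\nu(V(u),u)=\operatorname{vol}V(u)$, and put $\nu(X,v)=0$ wherever it is not yet defined. Set
$$a(X,v)=\nu(X,v)-\operatorname{vol}(X\cap\Omega(v)),\qquad s(v)=\max_X|a(X,v)|.$$
Then
$$\sum_Xa(X,v)=\nu(v)-\operatorname{vol}\Omega(v),\qquad \sum_va(X,v)=0.$$
Also $a(X,v)=0$ unless $X\subset B(v,10)$. Choose a point $x_X$ in each piece. The sum to be estimated equals
$$\sum_{X,v}(\psi(v)-\psi(x_X))\,a(X,v),$$
which gives the first assertion.

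Now assume closeness. By 2.1, near $v$ the $Q$-system consists of all the tetrahedral cells and, in some octahedral cells, the four quarters along one diagonal.

A point outside the $Q$-system therefore lies in an octahedral cell whose interior meets no barrier. Its nearest vertex belongs to that cell. So $V$-cells agree there with Voronoi cells, and $a(V(u),v)=0$ for all $u$. (The preprint version of [F] uses protruding tips of Voronoi cells instead of barriers. Here these occur only near the centers of octahedra in the $Q$-system, so the conclusion is the same.)

It remains to consider a simplex $Q$. For a regular tetrahedron the four values of $\operatorname{vor}$ are equal. For a quarter of a regular octahedron of edge $2$ they all vanish, by symmetry and the definition of $\delta_{oct}$. In both cases $\sigma(Q,v)=\operatorname{vor}(Q,v)$ at each vertex of $Q$, and $a(Q,v)=0$ for all $v$.

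For a perturbed simplex, $\nu(Q,v)$ is given by one of finitely many analytic expressions, each having this same value at the regular figure. The bound on $s(v)$ now follows from Lemma 2.2(3). ∎

## 4. A Constraint on Cells

Let $S$ be a nearly regular tetrahedron or octahedron, with $n$ vertices and $m$ edges. Attach a radius $r_a$ to each vertex $a$, and write the edge lengths as
$$\ell_{ab}=r_a+r_b+g_{ab},\qquad g_{ab}\ge0.$$
Let $\operatorname{sol}_a$ be the solid angle at $a$. Let $V_S$ and $s_S$ be the volume and solid angle of the regular figure of edge $2$. Define
$$E(S)=\operatorname{vol}S-\sum_a r_a^3\Big(\frac{V_S}{n}+\mu(\operatorname{sol}_a-s_S)\Big).$$

**Proposition 4.1.** *There is a constant $\mu$, the same for both shapes, with the following property. Let $r$ be the mean of the radii. If all $r_a/r-1$ and $g_{ab}/r$ are sufficiently small, then*
$$E(S)\ge c\,r^3\sum_{ab}\Big(\frac{g_{ab}}r+\frac{(r_a-r_b)^2}{r^2}\Big),$$
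*where the sum runs over the edges.*

*Proof.* By homogeneity take $r_a=1+\rho_a$ with $\sum\rho_a=0$. Put $q=\sum_{ab}(\rho_a-\rho_b)^2$, so that $|\rho|^2\le Cq$. Write $E=F-\mu G$, where
$$F=\operatorname{vol}S-\frac{V_S}n\sum_a r_a^3,\qquad G=\sum_a r_a^3(\operatorname{sol}_a-s_S).$$
Both functions are analytic in $(\rho,g)$ and vanish at the origin.

By symmetry and Euler's identity, the derivative of the volume with respect to each edge length is $3V_S/(2m)$. The terms of $F$ linear in $\rho$ are multiples of $\sum\rho_a$. Thus
$$F=\frac{3V_S}{2m}\sum g_{ab}+O\big(|\rho|^2+|g||\rho|+|g|^2\big).\tag{4.2}$$

The linear part of $G$ is the differential of $\sum\operatorname{sol}_a$. By symmetry it is a multiple of $\sum d\ell_{ab}$. It vanishes on dilations, so it is zero.

We compute the quadratic part of $G$ when $g=0$. Along the path $r_a=1+t\rho_a$, write
$$\operatorname{sol}_a=s_S+\alpha_at+\beta_at^2+O(t^3).$$
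Schläfli's formula says $\sum\ell_{ab}\,d\operatorname{dih}_{ab}=0$, where $\operatorname{dih}$ denotes dihedral angle. Each $\operatorname{sol}_a$ is a constant plus the sum of the dihedral angles at $a$, and $\ell_{ab}=r_a+r_b$. Hence $\sum r_a\,d\operatorname{sol}_a=0$. Comparing powers of $t$ gives
$$\sum\alpha_a=0,\qquad 2\sum\beta_a=-\sum\rho_a\alpha_a .$$
The coefficient of $t^2$ in $G$ is therefore
$$3\sum\rho_a\alpha_a+\sum\beta_a=\tfrac52\sum\rho_a\alpha_a.$$

To find $\alpha_a$, increase the single radius $r_a$ in the regular figure. The vertex $a$ moves outward along its axis of symmetry while the other vertices stay fixed. So $\operatorname{sol}_a$ has negative derivative, and in an octahedron the solid angle at the opposite vertex is unchanged. Symmetry and invariance under dilation now give
$$\alpha_a=\lambda\sum_{b\text{ adjacent to }a}(\rho_b-\rho_a),$$
where $\lambda>0$ depends only on the shape. Thus $\sum\rho_a\alpha_a=-\lambda q$, and
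$$G=-\tfrac52\lambda q+O\big(|\rho|^3+|g||\rho|+|g|^2\big).\tag{4.3}$$

Choose $\mu$ so that, for both shapes, $\frac52\mu\lambda q$ exceeds the $O(|\rho|^2)$ term of (4.2) by at least $q$. Since $g\ge0$, the remaining errors are absorbed when $\rho$ and $g$ are small. ∎

We fix $\mu$, and take $\theta$ small enough that the proposition applies to the cells at a regular vertex when $\varepsilon$ is small. This fixes $R_1$ and $\kappa$ as well.

## 5. Proof of Theorem 1

Let $L$ be a large parameter, and set $\beta=L^{-4}$ and $\varepsilon=L^{-6}$. Constants are independent of $L$ until it is fixed at the end of 5.4. Consider a periodic $\varepsilon$-graded packing.

**5.1. Preparation.** Extend the radii to the positive, periodic, $\varepsilon$-Lipschitz function
$$r(x)=\inf_v(r_v+\varepsilon|x-v|).$$
Replace $T$ by a finite cover whose periods exceed $2\max r$. Add balls $B(x,r(x))$ to $T$ until no more fit.

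An added ball lowers the left side of (1.1) by $\sqrt{32}\,r(x)^3$. It changes $e$ at a bounded number of vertices, all of comparable radius. So it suffices to prove (1.1) for the enlarged packing. We may thus assume that every point $x$ is within $2.1r(x)$ of a vertex.

Put $\Delta(v)=\operatorname{vol}\Omega(v)-\sqrt{32}\,r_v^3$. The left side of (1.1) is $\sum\Delta(v)$. Let $I$ be the set of irregular vertices, and define
$$J=\sum_{v\in I}r_v^3,\qquad d(x)=\inf_{v\in I}\frac{|x-v|}{r_v},\qquad \chi(x)=\min\Big(1,\frac{(d(x)-R_1)_+}{L}\Big).$$
If $I$ is empty, then $\chi=1$.

Over distances of at most $10Lr$, the function $\log r$ changes by $O(L^{-5})$. In particular, comparison of volumes gives
$$\sum_{d(v)\le t}r_v^3\le Ct^3J\qquad(1\le t\le2L).\tag{5.1}$$
The oscillation of $\chi$ on any ball $B(x,20r(x))$ is at most $C/L$.

Set
$$W=\{v\in\Lambda:d(v)\le2L\},\qquad Z=\frac1L\sum_{v\in W}r_v^3e(v).$$
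Since $e=1$ on $I$, (5.1) implies
$$\beta\sum_{v\in W}r_v^3\le \frac{CJ}L\le CZ.\tag{5.2}$$

**5.2. Away from the irregular vertices.** We claim that
$$\sum_v\chi(v)\Delta(v)\ge c_1\sum_v\chi(v)r_v^3e(v)-CZ.\tag{5.3}$$

If $\chi(v)>0$, then $v$ and all the vertices of the cells at $v$ are regular. For such a cell $S$ and a vertex $a$ of $S$, put
$$E(S,a)=\operatorname{vol}(S\cap\Omega(a))-r_a^3\Big(\frac{V_S}n+\mu(\operatorname{sol}_a-s_S)\Big).$$
By Lemma 2.2, $\sum_aE(S,a)=E(S)$.

Over the fourteen cells at $v$, the angles $\operatorname{sol}_v$ sum to $4\pi$, and so do the angles $s_S$. Moreover
$$\sum_{S\ni v}\frac{V_S}n=\frac84\cdot\frac{2\sqrt2}3+\frac66\cdot\frac{8\sqrt2}3=\sqrt{32}.$$
Hence $\Delta(v)=\sum_{S\ni v}E(S,v)$, and the left side of (5.3) is $\sum_S\sum_{a\in S}\chi(a)E(S,a)$.

The quantity $E(S,a)$ vanishes for a regular cell with equal radii and no gaps. By Lemma 2.2(3),
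$$|E(S,a)|\le Cr_a^3\Big(\varepsilon+\sum_{b\in S}e(b)\Big).$$
Replace each weight $\chi(a)$ by the largest value of $\chi$ at a vertex of $S$. The change is at most $C/L$, and is zero unless all vertices of $S$ lie in $W$. By (5.2), the total error is at most $CZ$. Proposition 4.1 now gives (5.3).

**5.3. Near the irregular vertices.** We claim that
$$\sum_v(1-\chi(v))\Delta(v)\ge c_2J-CZ.\tag{5.4}$$

The score is defined only for balls of one size, so we sort the balls by size. For $k\in\mathbb Z$, set
$$\phi_k(x)=\big(1-|\beta^{-1}\log r(x)-k|\big)_+,\qquad\psi_k=(1-\chi)\phi_k,\qquad\lambda_k=e^{(k-2)\beta}.$$
Then $\sum_k\psi_k=1-\chi$. Fix $k$ with $\psi_k\not\equiv0$, and rescale so that $\lambda_k=1$.

Within distance $L$ of the support of $\psi_k$ we have $1\le r\le e^{4\beta}$. In that region $\psi_k$ oscillates by at most $C/L$ on balls of radius $10$. Let $W_k$ be the set of vertices of $\Lambda$ within $30$ of the support, and put
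$$Z_k=\sum_{v\in W_k}\big(e(v)/L+\beta\big).$$
We have $W_k\subset W$.

The vertices with $r_v\ge1$ are the centers of a packing of unit balls. Extend it to a saturated periodic packing $\Lambda'$, with Voronoi cells $\Omega'$ and with the function $\nu$ of Section 3. Call the added vertices *ghosts*.

Near the support, $\Lambda'$ contains all vertices of $\Lambda$. There is no ghost within $60$ of a regular vertex there, because every point in that range is less than $2$ from $\Lambda$. Hence each ghost near the support is within $3$ of an irregular vertex. We make three comparisons.

First,
$$\sum_{v\in\Lambda}\psi_k(v)\operatorname{vol}\Omega(v)=\sum_{u\in\Lambda'}\psi_k(u)\operatorname{vol}\Omega'(u)+O(Z_k).$$
Each of the two sums is the integral over $T$ of the value of $\psi_k$ at the nearest vertex. The integrands differ only on the Voronoi cells of ghosts near the support, and there by at most $C/L$.

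Second, Lemma 3.2 gives
$$\sum_{u\in\Lambda'}\psi_k(u)\operatorname{vol}\Omega'(u)=\sum_{u\in\Lambda'}\psi_k(u)\nu(u)+O(Z_k).$$
For ghosts and irregular vertices we have used $s(u)\le C$. At a regular vertex $u$, the set $\Lambda'$ is $2\theta$-close in $B(u,50)$ to a Barlow packing of unit balls. Each edge length $\ell$ exceeds $2$ by its gap plus $O(\beta)$, so
$$s(u)\le C\Big(\beta+\sum_{|w-u|<4}e(w)\Big).$$

Third, $r_v^3=1+O(\beta)$ on the support. Define $\xi(u)=\nu(u)-\sqrt{32}$ for $u\in\Lambda\cap\Lambda'$, and $\xi(u)=\nu(u)$ for a ghost. Together the comparisons give
$$\sum_{v\in\Lambda}\psi_k(v)\Delta(v)\ge\sum_{u\in\Lambda'}\psi_k(u)\xi(u)-CZ_k.\tag{5.5}$$
By (H3), $\xi\ge0$.

Let $v\in I$ satisfy $\phi_k(v)\ge1/2$. Then some $u\in\Lambda'$ within $R_1$ of $v$ has $\xi(u)\ge\kappa$. Indeed, otherwise there is no ghost in that range, and Lemma 3.1 makes $\Lambda$ $\theta/2$-close in $B(v,200)$ to a Barlow packing. Dilating that packing about $v$ by the factor $r_v=1+O(\beta)$ would show that $v$ is regular.

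For this $u$ we have $\chi(u)=0$ and $\psi_k(u)\ge1/3$. Each $u$ serves at most $CR_1^3$ vertices $v$. So the sum on the right of (5.5) is at least $c$ times the number of such $v$.

Restore the scale and sum over $k$. Every $v\in I$ has $\phi_k(v)\ge1/2$ for some $k$, and every vertex belongs to at most five sets $W_k$. With (5.2), this proves (5.4).

**5.4. Absorbing the error.** Adding (5.3) and (5.4) gives
$$\sum_v\Delta(v)\ge c_1\sum_v\chi(v)r_v^3e(v)+c_2J-C_1Z .$$
The vertices with $\chi(v)\ge2C_1/(c_1L)$ contribute to $C_1Z$ at most half of the first term on the right.

The other vertices satisfy $d(v)\le R_1+2C_1/c_1$, a bound independent of $L$. By (5.1), they contribute at most $CJ/L$. Fix $L$ so large that this is at most $c_2J/2$. Then
$$\sum_v\Delta(v)\ge\frac{c_1}2\sum_v\chi(v)r_v^3e(v)+\frac{c_2}2J .$$
Finally, $\sum(1-\chi)r_v^3e(v)\le CL^3J$ by (5.1). This proves (1.1), with $\varepsilon_0=L^{-6}$.

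If the deficit is zero, then $e\equiv0$. Every ball is then regular and touches twelve balls of its own size. All cells are regular, so these twelve form the fcc or hcp arrangement. By 2.1 the packing is a Barlow packing. ∎

*Proof of the Corollary.* Take a finite subfamily of the balls in the box and reflect it repeatedly in the walls. The resulting periodic packing is $\varepsilon_0$-graded, because the map folding space onto the box does not increase distances. Theorem 1 gives the first assertion.

The second follows by cutting space into large cubes, since the balls that meet the walls occupy a negligible fraction of the volume. If the radii lie in $[1,1+2\varepsilon_0]$, then $|r_v-r_w|\le2\varepsilon_0\le\varepsilon_0|v-w|$. ∎

## 6. Twin Planes

From now on all balls have radius $1$. Write $K_t=(-t,t)^3$.

A *Barlow atlas* on an open set $U$ assigns a Barlow tiling $\mathcal B_x$ to each $x\in U$, subject to one condition: the cells of $\mathcal B_x$ containing $x$ are cells of $\mathcal B_y$ for all $y$ near $x$.

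**Proposition 6.1.** *Let $T_1,T_2,T_3\subset\mathbb R$ be open sets containing $0$, and let*
$$U=\{x\in K_{50\rho}:x_i\in T_i\text{ for some }i\}.$$
*For every Barlow atlas on $U$ there is a single Barlow tiling $\mathcal B$ that contains, for each $x\in U\cap K_\rho$, the cells of $\mathcal B_x$ containing $x$.*

*Proof.* Call a plane $\Pi$ *twin at* $x\in\Pi\cap U$ if it is a twin plane of $\mathcal B_x$. This property is locally constant on $\Pi\cap U$.

We first show that, for $t\le6\rho$, all points of $\Pi\cap U\cap K_t$ lie in one component of $\Pi\cap U$. Let $k$ index a largest coordinate, in absolute value, of the normal to $\Pi$.

A point $x$ of $\Pi\cap U\cap K_t$ lies on a plane $\{y_i=x_i\}$ whose intersection with $K_{50\rho}$ is in $U$. This plane shares a line through $x$ with $\Pi$. Follow the line until its fastest varying coordinate vanishes. We reach a coordinate plane $\{y_j=0\}$ inside $K_{2t}$.

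If $j=k$, repeat the step. We are then inside $K_{4t}$, on a coordinate plane with $j\ne k$. Since $\Pi$ is a graph with slopes at most $1$ over $\{y_k=0\}$, we can follow $\Pi\cap\{y_j=0\}$ to the $k$th axis without leaving $K_{8t}$. The plane $\Pi$ meets that axis in just one point, so the claim follows.

Let $U'=U\cap K_\rho$, a connected open set. Let $\mathcal P$ be the set of planes that are twin at some point of $U'$. By the claim, each is twin at all of its points in $U\cap K_{6\rho}$.

We show that the planes of $\mathcal P$ are parallel. If not, some path in $U'$, avoiding edges and transverse to faces, crosses two nonparallel twin planes consecutively. Between the crossings, the cells belong to one fcc tiling. So the two planes meet at the angle $\arccos(1/3)$.

Both planes are less than $\sqrt3\rho$ from the origin, so their line of intersection meets $K_{3\rho}$. This line therefore meets a coordinate plane at a point $z\in U\cap K_{6\rho}$. Both planes are twin at $z$, which is impossible in the Barlow tiling $\mathcal B_z$.

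If $\mathcal P$ is empty, take $\mathcal B$ to be the fcc tiling of any cell of the atlas at a point of $U'$. Otherwise start at a cell along a twin face that meets $U'$. Let $\mathcal L$ be the family of layers of its fcc tiling parallel to that face.

Along a path in $U'$, the fcc tiling of the current cell changes only by reflections in planes of $\mathcal P$. By induction each of these planes belongs to $\mathcal L$, and the reflections preserve $\mathcal L$. Thus $\mathcal P\subset\mathcal L$.

Let $\mathcal B$ be the Barlow tiling with layers $\mathcal L$ and twin planes $\mathcal P$ that contains the starting cell. A cell, one of its faces, and the knowledge of whether that face is twin determine the next cell. Induction along paths shows that the atlas agrees with $\mathcal B$ on $U'$. ∎

## 7. Proof of Theorem 2(a)

The bound $M_R\le C$ is trivial. Saturating the packing periodically adds at most $\delta/\sqrt{32}$ vertices per unit volume. The value of $M_R$ for the original packing exceeds the new value by at most $C\delta$. So we may assume that $\Lambda$ is saturated. Theorem 1 gives
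$$\sum_v e(v)\le C\delta\operatorname{vol}T.$$

Fix $x_0$, and let $K'$ be the cube of half-side $200R$ centered at $x_0$. Let $N$ be the sum of $e(v)$ over the vertices in space within $60$ of $K'$. The mean of $N$ over $x_0$ is at most $CR^3\delta$. It is therefore enough to prove
$$m_R(x_0)\le CN/R.\tag{7.1}$$
We may assume $N\le c_0R$ for a small constant $c_0$.

**7.1. Choice of planes.** Put
$$p(x)=\sum_{|v-x|<50}e(v),\qquad p^*(x)=\sum_{|v-x|<60}e(v).$$
For a plane $P$ parallel to a coordinate plane, set $w(P)=\int_{P\cap K'}p^*$.

Since $\int_{K'}p^*\le CN$, Markov's inequality lets us choose a new origin in $B(x_0,R)$ with the following properties:

1. The three coordinate planes have $w\le CN/R$.
2. The integrals of $p^*$ along the three axes in $K'$ are at most $CN/R^2$.
3. $p^*(0)\le CN/R^3$.

Set $\rho=3R$. For $x\in P\cap K_{50\rho}$ we have $p(x)\le w(P)$, because $p(x)\le p^*(y)$ whenever $|x-y|\le10$.

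Fix a small constant $\gamma$, and call $P$ *clean* if $w(P)<\gamma$. For small $c_0$ the coordinate planes are clean. Let $T_3$ be the set of heights in $(-50\rho,50\rho)$ of clean horizontal planes. Let $T_1,T_2$ be open intervals about $0$ such that the planes $\{x_i=t\}$, $t\in T_i$, are clean.

Form $U$ as in Proposition 6.1. It is simply connected, since the maps $x\mapsto(tx_1,tx_2,x_3)$, $0\le t\le1$, retract it to the third axis. For $x\in U$ we have $p(x)<\gamma$, so all vertices within $50$ of $x$ are regular.

**7.2. Charts.** For $x\in U$, a *chart* at $x$ is defined on the vertices of the cells meeting $B(x,20)$. It is the matching of these vertices with a Barlow packing, followed by an isometry. Extend it affinely over the barycentric subdivision of each cell.

A chart takes cells to regular cells, and adjacent cells to opposite sides of their common face. It is thus determined by its restriction to one cell. Propagating Lemma 2.2(3) along chains of boundedly many cells shows that every chart is within $Cp(x)$ of an isometry on $B(x,20)$.

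Charts continue uniquely along paths in $U$. Since $U$ is simply connected, we may choose charts $\varphi_x$ such that $\varphi_y=\varphi_x$ on $B(x,10)$ for all $y$ near $x$.

Let $\zeta$ be a smooth radial function of integral $1$ supported in the unit ball. Define
$$f(x)=\int\varphi_x(x+y)\,\zeta(y)\,dy.$$
Then $f$ is smooth on $U$. Convolution with $\zeta$ preserves affine maps, so
$$|f(x)-\varphi_x(x)|+\operatorname{dist}(Df(x),O(3))+|D^2f(x)|\le Cp(x).\tag{7.2}$$

Let $x$ lie on one of the clean planes $P$ used to form $U$, say a horizontal one. Integrating a mixed second derivative over a rectangle in $P$ gives
$$f(x_1,x_2,x_3)=f(x_1,0,x_3)+f(0,x_2,x_3)-f(0,0,x_3)+O(w(P)).$$
Apply the same identity, in the two vertical coordinate planes, to the first two terms on the right. We obtain
$$f(x)=f(x_1,0,0)+f(0,x_2,0)+f(0,0,x_3)-2f(0)+O(w(P)+N/R).$$
The same argument applies to the other planes used to form $U$.

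On each axis, $f$ differs from its first-order Taylor polynomial at $0$ by at most $CR\cdot N/R^2$. Also $Df(0)$ is within $CN/R^3$ of $O(3)$. After composing all charts with one isometry, we conclude from (7.2) that
$$|\varphi_x(x)-x|\le C(w(P)+N/R)\qquad(x\in P\cap K_{50\rho}).\tag{7.3}$$
Choose $\gamma$ and $c_0$ so that the right side is small.

**7.3. The comparison packing.** Let $\mathcal B_x$ be a Barlow tiling in which $\varphi_x$ takes its values. The chart is close to an isometry and nearly fixes $x$. Hence the cells of $\mathcal B_x$ containing $x$ are images of cells of $\Lambda$ meeting $B(x,1)$. It follows that the $\mathcal B_x$ form an atlas. Let $\mathcal B$ be the tiling given by Proposition 6.1.

For a point $x\in B(x_0,R)\subset K_\rho$, write $P_x$ for the horizontal plane through it.

Suppose that $v\in\Lambda\cap B(x_0,R)$ and that $P_v$ is clean. Then $\varphi_v(v)$ is a vertex of $\mathcal B_v$ less than $1$ from $v$. By 2.1 it belongs to every cell of $\mathcal B_v$ containing $v$, and hence to $\mathcal B$. So (7.3) bounds $\operatorname{dist}(v,\mathcal B)$.

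Suppose instead that $b$ is a vertex of $\mathcal B$ in $B(x_0,R)$ and that $P_b$ is clean. Then $b=\varphi_b(v)$ for some $v\in\Lambda$, and
$$|v-b|\le|\varphi_b(v)-\varphi_b(b)|+Cp(b)\le C(w(P_b)+N/R).$$

If $P_x$ is not clean, then $1\le w(P_x)/\gamma$. Thus in every case the summand at $x$ in the definition of $m_R(x_0)$ is at most $C(w(P_x)+N/R)$.

A vertex $u$ contributes at most $Ce(u)$ to $w(P_x)$, and only if $|x_3-u_3|\le60$. At most $CR^2$ of the summands satisfy this condition. The total of all summands is therefore at most $CR^2N$. This proves (7.1). ∎

## 8. Crossing Stacking Faults

We prove Theorem 2(b). The fcc packing has vertex set
$$D=\sqrt2\,\{(a,b,c)\in\mathbb Z^3:a+b+c\text{ even}\}.$$
Define
$$h_\pm(x)=\frac{x_1+x_2\pm x_3}{2\sqrt2},\qquad b_\pm=\frac{\sqrt2}3(1,1,\mp2).$$
The integer levels of $h_+$ and $h_-$ are two families of layers of $D$. We have $h_\pm(b_\pm)=0$ and $3b_\pm\in D$.

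Translating all the layers above a given level of $h_\pm$ by $b_\pm$ produces another packing. Indeed, up to the reflection $x_3\mapsto-x_3$, the vectors between the two adjacent layers become $\frac{\sqrt2}3(i,j,k)$ with $i\equiv j\equiv k\equiv1\pmod 3$ and $i+j+k=6$. These have length at least $2$.

For a large integer $n$, let $\alpha(t)\in\{0,1,2\}$ be the residue of $\lfloor t/n\rfloor$ modulo $3$. Displace each $x\in D$ by
$$u(x)=\alpha(h_+(x))\,b_++\alpha(h_-(x))\,b_- .$$
The *fault planes* are given by $h_\pm\in n\mathbb Z-\frac12$. Delete the points of $D$ that are within $7$ of a fault plane from each of the two families. Let $\Lambda$ consist of the remaining points after displacement.

Any two displacements differ by less than $5$, so only points less than $7$ apart could collide. Two such remaining points are separated by at most one fault plane. Across it, $u$ jumps by $b_\pm$ modulo a lattice vector parallel to the plane. Hence $\Lambda$ is a packing. It is periodic, and its deficit is $O(n^{-2})$.

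**Lemma 8.1.** *If $R_0\le R\le n/10$ and $x$ is within $R/10$ of the intersection of two nonparallel fault planes, then $m_R(x)\ge c$.*

*Proof.* The window $B(x,R)$ contains two balls $B_\pm$ of radius $R/10$, in opposite sectors between the faults. In them $\Lambda$ coincides with $D+u_0+b_\pm$, for a common vector $u_0$.

Suppose that $m_R(x)<\eta$, and let $\mathcal B$ be a Barlow packing witnessing this inequality. Let $\omega$ be a vector of length $2\pi/h$ normal to its layers. Then $e^{i\omega\cdot b}$ has a constant value $z$ on the vertices $b$ of $\mathcal B$. The function $F(v)=|e^{i\omega\cdot v}-z|$ satisfies
$$\sum_{v\in\Lambda\cap B(x,R)}F(v)\le C\eta R^3 .$$

Let $t$ belong to a fixed basis of $D$, and let $k$ be an integer with $0\le k\le cR$. There are at least $cR^3$ pairs of vertices $v,v+kt$ in $B_+$. Averaging over them gives $|e^{ik\omega\cdot t}-1|\le C\eta$. For small $\eta$, since this holds for every such $k$, the number $\omega\cdot t$ is within $C\eta/R$ of $2\pi\mathbb Z$.

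Thus $\omega$ is within $C\eta/R$ of a vector $\omega_0$ with $\omega_0\cdot D\subset2\pi\mathbb Z$. The only such vectors with length near $2\pi/h$ are
$$\omega_0=\frac{\pi}{\sqrt2}(\pm1,\pm1,\pm1).$$
Each of them satisfies $\omega_0\cdot(b_+-b_-)=\pm4\pi/3$.

Choose vertices $v_\pm\in B_\pm$ with $F(v_\pm)\le C\eta$. Then $\omega\cdot(v_+-v_-)$ is within $C\eta$ of $2\pi\mathbb Z$. It is also within $C\eta$ of $\pm4\pi/3+2\pi\mathbb Z$. This is impossible for small $\eta$. ∎

The points $x$ covered by the lemma fill a fraction at least $cR^2/n^2$ of space, so $M_R\ge cR^2/n^2$. Take $n=\lceil C\max(R,\delta^{-1/2})\rceil$ with $C$ large. The deficit is then at most $\delta$, and $M_R\ge c\min(1,R^2\delta)$. This proves Theorem 2(b). ∎
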